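\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\usepackage[text={6.3in,8.8in},centering,letterpaper]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\CP{\mathbb{CP}^2}
\def\bCP{\overline{\mathbb{CP}^2}}
\def\BN{\operatorname{BN}}
\def\Cone{\operatorname{Cone}}
\def\lk{\operatorname{lk}}
\def\one{\mathbf{1}}
\def\cK{\mathcal{K}}
\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}
\def\cT{\mathcal{T}}
\def\fs{\mathfrak{s}}

\begin{document}

\title{Zero surgeries and the vanishing of Rasmussen's invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

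\begin{abstract}
We prove that a knot with the same $0$-surgery as a slice knot has vanishing Rasmussen invariant, over every field. Thus the strategy of Manolescu and Piccirillo for detecting an exotic four-sphere with the $s$ invariant cannot succeed for any RBG link. The theorem also holds with ``biprojectively H-slice'' in place of ``slice.'' By the same method we show that $s$ bounds the slice genus in every homotopy $4$-sphere that can be built without $1$-handles or without $3$-handles, and in the boundary of every contractible $5$-dimensional $2$-handlebody.
\end{abstract}

\maketitle

\section{Introduction}

Rasmussen's invariant $s$ vanishes on slice knots \cite{Ras}, but the proof uses the standard smooth structure on $B^4$. Freedman, Gompf, Morrison and Walker \cite{FGMW} proposed to exploit this: a knot with $s\neq0$ that bounds a disk in a homotopy $4$-ball would show that the ball is exotic. Manolescu and Piccirillo \cite{MP} turned the proposal into a problem about pairs of knots. If $K$ is slice and $S^3_0(K)\cong S^3_0(K')$, then $K'$ bounds a disk in a homotopy ball, so it would suffice to arrange that $s(K')\ne0$. They showed that all $0$-surgery homeomorphisms come from RBG links, and found five topologically slice knots $K$ having a companion $K'$ with $s(K')=-2$. Hence, if one of the five were slice, an exotic four-sphere would exist \cite[Theorem 1.3]{MP}.

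Nakamura \cite{Nak} proved that these knots are not slice, and ruled out the six-parameter family that contains them. He also treated further special RBG links, assuming an adjunction inequality that was later proved by Ren \cite{Ren}. His method requires an auxiliary framed knot to be slice in a definite connected sum of projective planes, and he gave $0$-surgery homeomorphisms to which it does not apply. Dunfield and Gong \cite{DG} then generated half a million pairs of knots with the same $0$-surgery. By finding suitable RBG links they proved that $25$ knots are not slice, and four other pairs gave new candidates for exotic spheres. One of these spheres is now known to be standard \cite{OS}. The general strategy has remained open; see \cite{Man} and \cite[Section 2.1]{KS}.

In this paper we settle it, with no hypothesis on the homeomorphism. For a closed $4$-manifold $W$, let $W^\circ$ be the complement of an open ball. As in \cite{MP}, a knot is \emph{H-slice} in $W$ if it bounds a nullhomologous disk in $W^\circ$. It is \emph{biprojectively H-slice}, or \emph{BPH-slice}, if it is H-slice in both $\#^n\CP$ and $\#^n\bCP$ for some $n$. Slice knots are BPH-slice.

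\begin{theorem}\label{thm:main}
If $K$ is BPH-slice and $S^3_0(K)\cong S^3_0(K')$, then $s(K')=0$, over every field.
\end{theorem}

So no knot selected by the criterion behind \cite[Theorem 1.3]{MP} can be slice, whichever RBG link it comes from. Put positively, the Rasmussen invariant of \emph{any} knot with the same $0$-surgery as $K$ is a slice obstruction for $K$. For knots with the same trace, this is the principle that Piccirillo applied to the Conway knot \cite{Pic}. The theorem also covers the $23$ candidates for an exotic $\#^n\CP$ in \cite[Theorem 1.4]{MP}, since all of them are H-slice in $\#^3\bCP$.

The method applies to other homotopy spheres as well.

\begin{theorem}\label{thm:spheres}
Let $X$ be a homology $4$-sphere of one of the following kinds.
\begin{itemize}
\item[(a)] $X$ has a handle decomposition with no $1$-handles, or one with no $3$-handles.
\item[(b)] $X$ bounds an acyclic $5$-manifold built from handles of index at most $2$.
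\item[(c)] $X$ is the union of a slice disk exterior for a link $L$ and the $0$-trace of a link $L'$ with the same number of components, glued by a homeomorphism $S^3_0(L)\cong S^3_0(L')$.
\end{itemize}
If a knot $K$ bounds a surface of genus $g$ in $X^\circ$, then $|s(K)|\le 2g$.
\end{theorem}

\begin{corollary}\label{cor:ribbon}
Suppose that $S^3_0(K)$ bounds a $4$-manifold that has the homology of a circle and is built from handles of index at most $2$. Then $s(K)=0$. In particular, $s(K)=0$ if $K$ is fibered and its closed monodromy extends over a handlebody.
\end{corollary}

The inequality in Theorem~\ref{thm:spheres} was proved for Gluck twists by Manolescu, Marengon, Sarkar and Willis \cite{MMSW}, using the fact that these become standard after adding a projective plane. Our argument does not standardize the manifolds, even stably. Both theorems come from a result about the following operation, which for $p=1$ is a case of the pochette surgery of \cite{IM}.

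\begin{definition}\label{def:linked}
Let $W$ be a closed, simply connected $4$-manifold. Let $S_1,\dots,S_p\subset W$ be disjoint nullhomologous $2$-spheres, and let $\gamma_1,\dots,\gamma_p$ be disjoint framed circles in their complement with $\lk(\gamma_i,S_j)=\delta_{ij}$. Surgery on all the $S_i$ and all the $\gamma_i$ is called a \emph{linked surgery} on $W$.
\end{definition}

\begin{theorem}\label{thm:linked}
Let $X$ be obtained from $\#^n\CP$, $n\ge0$, by a finite sequence of linked surgeries. If $K$ bounds a nullhomologous surface of genus $g$ in $X^\circ$, then $s(K)\ge-2g$.
\end{theorem}

Here is the idea. A surface in $X$ runs some number of times over the disk glued to $\gamma_i$. In $W$ that disk is missing, and $\gamma_i$ only bounds a surface $G_i$ of higher genus. By adding copies of $S_i$ to $G_i$ we can change its framing as much as we like, while keeping its genus fixed. Our main technical result, Theorem~\ref{thm:model}, says that as far as $s$ can tell, enough twisting in the framing makes up for the genus.

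\begin{remark}
We do not prove that $s$ vanishes on knots that are slice in an arbitrary homotopy ball, nor do we treat knots that are H-slice in $\#^n\CP$ for only one orientation; see Section~\ref{sec:questions}. Exotic four-spheres have recently been announced by OpenAI; see \cite{AP} for an account. They are detected by skein lasagna modules rather than by $s$, and we make no use of them.
\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:adm} we introduce admissible links, which behave like slice links in genus bounds. In Section~\ref{sec:twists} we study the complex of a full twist, and in Section~\ref{sec:model} we use it to prove that certain cables are admissible. Section~\ref{sec:linked} contains the proof of Theorem~\ref{thm:linked}. In Section~\ref{sec:apps} we deduce the other results.

\subsection{Conventions}
Manifolds and surfaces are smooth and oriented, and a surface bounded by a knot is connected. Links are oriented, $|L|$ is the number of components of $L$, and $\overline L$ is its mirror. We write $\nu$ for a tubular neighborhood. We fix a field $\F$, and $s$ denotes the Rasmussen invariant over $\F$. The original invariant corresponds to $\F=\Q$.

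\section{Admissible links}\label{sec:adm}

Let $\BN(L)$ be the Bar-Natan homology of $L$, defined over $\F[h]$ from the Frobenius algebra $\F[h,x]/(x^2-hx)$. It has a homological and a quantum grading, and $x$ and $h$ have quantum degree $-2$. We recall some standard facts from \cite{Ras,BW}; see \cite{MTV,Ren} for arbitrary fields.

The localization $h^{-1}\BN(L)$ is free over $\F[h^{\pm1}]$ on the Lee classes $\fs_o$, one for each orientation $o$. The class of the given orientation has homological degree $0$. A point $p$ on a diagram of $L$ gives a chain map $x_p$, multiplication by $x$ at $p$. It acts on $\fs_o$ by $h$ or by $0$, according to the checkerboard color of the region that lies to the left of $p$ for the orientation $o$.

Call $z\in\BN(L)$ \emph{essential} if its $\fs_o$-coefficient is nonzero, where $o$ is the given orientation. Choose one point $p$ on each component, take whichever of $x_p$ and $h-x_p$ does not kill $\fs_o$, and let $\epsilon$ be the product of these operators. Then $\epsilon$ kills all the other Lee classes, so
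\begin{equation}\label{eq:ess}
z\text{ is essential}\iff \epsilon z\text{ is not $h$-torsion}.
\end{equation}

Let $\rho(L)$ be the largest quantum degree of a homogeneous essential class. The Beliakova--Wehrli invariant $s(L)$ is one more than the largest degree of a class that localizes to a nonzero multiple of $\fs_o$. Modulo torsion, $\BN(L)$ and $\BN(\overline L)$ are dual, and their Lee bases are dual up to units. Therefore
\[
\rho(L)=1-s(\overline L).
\]
In particular $\rho(K)=s(K)+1$ for a knot, and $\rho(L)=|L|$ for an unlink. The invariant $\rho$ is additive under split union. If $F\subset S^3\times I$ is a cobordism from $L_0$ to $L_1$, each of whose components meets $L_1$, then the usual cobordism inequality reads
\begin{equation}\label{eq:cob}
\rho(L_1)\ge\rho(L_0)+\chi(F).
\end{equation}

\begin{definition}
A link $L$ is \emph{admissible} if $\rho(L)\ge|L|$.
\end{definition}

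We need one computation from the literature. The case $d=0$ goes back to \cite{MMSW}.

\begin{theorem}[{Ren \cite[Theorem 1.1]{Ren}}]\label{thm:ren}
Orient the torus link $T(m,m)$ with $(m+d)/2$ strands in one direction and $(m-d)/2$ in the other, where $d\ge0$. Over any field, its $s$ invariant is $(d-1)^2-(m-d)$. Equivalently,
\[
\rho(T(m,-m))=m-d(d-1).
\]
\end{theorem}

Thus $T(m,-m)$ is admissible when $d$ is $0$ or $1$.

\begin{lemma}\label{lem:insert}
Let $Q$ be an oriented tangle consisting of an $m$-strand string link and possibly some closed components, and let $\widehat Q$ be its closure. Let $L_Q$ be obtained from a link $L$ by replacing $m$ parallel strands with $Q$, respecting orientations. If $L$ and $\widehat Q$ are admissible, then so is $L_Q$.
\end{lemma}

\begin{proof}
The link $L_Q$ is obtained from the split union of $L$ and $\widehat Q$ by $m$ oriented band moves. By \eqref{eq:cob} we have $\rho(L_Q)\ge|L|+|\widehat Q|-m=|L_Q|$.
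\end{proof}

\section{Full twists}\label{sec:twists}

The results of this section are modeled on two known ideas. One is the categorical diagonalization of the full twist, due to Elias and Hogancamp \cite{EH}. The other is the convergence of powers of the full twist to a complex with no through-strands, due to Rozansky \cite{Roz}; see also \cite{Wil}. We prove the versions that we need, starting from Theorem~\ref{thm:ren}.

\subsection{Notation}
We work in Bar-Natan's category of crossingless tangles and dotted cobordisms \cite{BN}, for the Frobenius algebra above. A dot stands for $x$, and the neck-cutting relation replaces a tube by $x'+x''-h$, where $x'$ and $x''$ are dots on its two sides. Closed components of tangles are removed by delooping. An oriented tangle has a bounded complex, well defined up to bigraded homotopy equivalence and compatible with planar gluing. We allow chain maps of any bidegree, and shift the target when forming a cone.

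We write $AB$ for $A$ stacked on top of $B$, and $A\sqcup B$ for $A$ next to $B$. If $f$ is a chain map, then $fB$ is $f$ stacked on the identity of $B$, and $f^N$ is the stack of $N$ copies of $f$.

Let $m$ be even. Let $\cK_m$ be the homotopy category of bounded complexes with $m$ endpoints at the top and $m$ at the bottom, and let $\one=\one_m$ be the identity tangle. The subcategory \emph{generated} by some objects is their closure under shifts, cones and homotopy equivalence. Let $\cI_d\subset\cK_m$ be generated by the crossingless tangles with at most $d$ through-strands. It is a two-sided ideal for stacking, and $\cI_m=\cK_m$.

Let $T=T_m$ be the complex of the left-handed full twist, with the strands oriented alternately up and down, and let $T^{-1}$ be that of the right-handed twist. Let $\cT\subset\cK_m$ be generated by $\one,T,T^2,\dots$. It is closed under stacking.

A \emph{cup diagram of width $d$} is a crossingless tangle $a$ with $m$ endpoints at the top and $d$ at the bottom, made of $d$ through-strands and $(m-d)/2$ cups. We write $\bar a$ for its reflection in a horizontal line. Every crossingless tangle in $\cK_m$ without closed components has the form $a\bar b$, for cup diagrams $a$ and $b$ of the same width. Pulling the cups through the twist gives
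\begin{equation}\label{eq:pull}
T_m\,a\simeq a\,T_d ,
\end{equation}
with no shift, where $T_0$ is the empty tangle.

The braid diagram of $T_d$ has $d^2/2$ positive and $d^2/2-d$ negative crossings. The last term of its complex is a shift of $\one_d$, and all the other terms have fewer than $d$ through-strands. The inclusion of the last term is a chain map
\[
\iota_d\colon\one_d\to T_d\quad\text{of bidegree }\bigl(d^2/2,\ d^2/2+d\bigr).
\]

Finally, there are saddle cobordisms $\one\to a\bar a\to\one$, each with one saddle for every cup of $a$. By neck-cutting, their composite is
\[
\zeta_a=\prod(x_i+x_j-h),
\]
where the product is over the pairs of endpoints $\{i,j\}$ of the cups. Suppose that these $m$ strands lie in a link diagram, and that an orientation $o$ gives opposite directions to the two strands of each pair. Since $j-i$ is odd, $x_i$ and $x_j$ agree on $\fs_o$. Hence $\zeta_a$ multiplies $\fs_o$ by a unit of $\F[h^{\pm1}]$.

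\subsection{Maps to the full twist}

\begin{lemma}\label{lem:eigen}
\textup{(a)} There is a map $\alpha\colon\one\to T$ of bidegree $(0,0)$ such that $\alpha E$ is a homotopy equivalence for every $E\in\cI_0$.

\textup{(b)} For each cup diagram $a$ of width $d>0$, there is a map $\alpha_a\colon\one\to T$ of homological degree $d^2/2$ such that $\Cone(\alpha_a)\,a$ is homotopy equivalent to a bounded complex whose terms have fewer than $d$ through-strands.
\end{lemma}

\begin{proof}
Let $a$ have width $d\ge0$. Orient its through-strands upward and its cups arbitrarily, and let $o$ be the resulting orientation of the $m$ strands. When $d=0$ we take $o$ to be alternating, which is a valid choice for all $a$ at once.

Theorem~\ref{thm:ren} gives an essential class of bidegree $(0,m-d(d-1))$ for the link $T(m,-m)$ with orientation $o$. Homotopy classes of maps from $\one$ to a complex are the same as homology classes of its closure, with quantum degree lowered by $m$, and this identification respects dots. Changing from $o$ to the alternating orientation raises the number of positive crossings by $d^2/2$, so it shifts the bigrading by $(d^2/2,3d^2/2)$. We obtain a map $f\colon\one\to T$ with the same bidegree as $\iota_d$.

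Since the class is essential, $f\circ\zeta_a$ is not nullhomotopic. This map factors as
\[
\one\longrightarrow a\bar a\xrightarrow{\ fa\bar a\ }Ta\bar a\longrightarrow T,
\]
so $fa\colon a\to Ta\simeq aT_d$ is not nullhomotopic either. A chain map $a\to aT_d$ of this bidegree is a degree zero endomorphism of $a$ followed by $a\iota_d$. As $a$ has no closed components, such an endomorphism is a scalar. Thus $fa$ corresponds to a nonzero scalar multiple of $a\iota_d$, and
\[
\Cone(f)\,a\simeq a\,\Cone(\iota_d).
\]
For $d>0$ this proves (b). For $d=0$ it says that $\Cone(f)\,a\simeq0$ for every $a$ of width zero. Then $\Cone(f)$ annihilates $\cI_0$, which proves (a).
\end{proof}

We fix such maps for each even $m$.

\begin{lemma}\label{lem:conseq}
Let $E\in\cI_0$.
\begin{itemize}
\item[(a)] If $a$ has positive width, then $\alpha_a^NE$ is nullhomotopic for all large $N$.
\item[(b)] For each $j\ge0$, every map $\pi\colon E\to\one$ of bidegree $(0,0)$ factors through $T^{-j}$, by maps of bidegree $(0,0)$.
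\end{itemize}
\end{lemma}

\begin{proof}
The map in (a) goes from the bounded complex $E$ to $T^NE\simeq E$, and has homological degree at least $2N$. For (b), let $\beta\colon T^{-j}\to T^{-j}T^j\simeq\one$ be induced by $\alpha^j$. Then $\beta E$ is invertible, and $\pi=\beta\circ(T^{-j}\pi)\circ(\beta E)^{-1}$.
\end{proof}

\begin{lemma}\label{lem:ess}
Suppose that a link diagram contains $m$ parallel, alternately oriented strands. The map on $\BN$ given by applying $\alpha$ to these strands takes essential classes to essential classes.
\end{lemma}

\begin{proof}
Define $\epsilon$ using points outside the twisting region. The same formula for $\epsilon$ serves for both links, and it commutes with the map. By \eqref{eq:ess}, it suffices to show that $\fs_o$ is not in the kernel after inverting $h$. The kernel is a quotient of the homology of the diagram with $\Cone(\alpha)$ inserted. Let $a$ have width zero. Since $\Cone(\alpha)\,a\bar a\simeq0$, the operator $\zeta_a$, placed just below the twisting region, kills that homology. But it multiplies $\fs_o$ by a unit.
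\end{proof}

\subsection{Two lemmas on homological functors}
By a \emph{homological functor} we mean a functor from $\cK_m$ to bigraded vector spaces that commutes with shifts and takes exact triangles to long exact sequences.

\begin{definition}
A homological functor $\Psi$ is \emph{nilpotent} if, for every $B\in\cK_m$, every $z\in\Psi(B)$ and every cup diagram $a$ of positive width, there is an $N$ with $\Psi(\alpha_a^NB)\,z=0$.
\end{definition}

The point of the next lemma is that the object $E$ lies in both $\cT$ and $\cI_0$.

\begin{lemma}\label{lem:lift}
Let $\Psi$ be nilpotent and $z\in\Psi(\one)$. Then there are $E\in\cT\cap\cI_0$ and $\pi\colon E\to\one$ of bidegree $(0,0)$ such that $z$ is in the image of $\Psi(\pi)$.
\end{lemma}

\begin{proof}
List the cup diagrams of positive width as $a_1,\dots,a_l$, in order of non-increasing width. Set $E_0=\one$ and $z_0=z$. Given $z_{i-1}\in\Psi(E_{i-1})$, choose $N_i\geq1$ so that $\alpha_{a_i}^{N_i}E_{i-1}$ kills it. Let $F_i\in\cT$ be the shifted cone in the exact triangle
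\[
F_i\longrightarrow\one\xrightarrow{\ \alpha_{a_i}^{N_i}\ }T^{N_i},
\]
and set $E_i=F_iE_{i-1}$. By exactness, $z_{i-1}$ lifts to some $z_i\in\Psi(E_i)$. Thus $z$ lifts to $E=F_l\cdots F_1\in\cT$.

It remains to show that $E\in\cI_0$. For $a$ of width $d$, let $\cJ_a\subset\cK_m$ be generated by the objects $aY$, where $Y$ is any crossingless tangle with $d$ endpoints at the top and $m$ at the bottom. By \eqref{eq:pull}, left multiplication by any object of $\cT$ preserves $\cJ_a$. If $a=a_i$, then $F_i$ is an iterated extension of shifts of the objects $T^j\Cone(\alpha_a)$. Hence $F_i\,\cJ_a\subset\cI_{d-2}$, by Lemma~\ref{lem:eigen}(b).

It follows that the product of all the $F_i$ with $a_i$ of width $d$ sends each of the corresponding $\cJ_{a_i}$ into the ideal $\cI_{d-2}$. So it sends $\cI_d$ into $\cI_{d-2}$. Starting from $\one\in\cI_m$ and applying this for $d=m,m-2,\dots,2$, we get $E\in\cI_0$.
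\end{proof}

For even $n$, let $\Theta=T_n\sqcup T_n\in\cK_{2n}$.

\begin{lemma}\label{lem:drift}
Let $\Psi$ be a homological functor on $\cK_{2n}$ that vanishes on $\cI_0$, and each of whose values is bounded below in homological degree. Then the lowest homological degree of $\Psi(\Theta^r)$ tends to infinity with $r$.
\end{lemma}

\begin{proof}
Consider the finitely many tangles $y=y_1\sqcup y_2$, where $y_1,y_2\in\cK_n$ are crossingless and have no closed components. Let $\mu_e(r)$ be the lowest homological degree occurring in any $\Psi(\Theta^ry)$ for which $y$ has at most $e$ through-strands. By hypothesis $\mu_0(r)=\infty$.

Suppose that $y$ has some through-strands. By \eqref{eq:pull}, $\Theta y$ is homotopy equivalent to a bounded complex in homological degrees at least $-2n^2$. One summand is $y$, in degree at least $2$, and the others are tangles of the same kind with fewer through-strands. Therefore, for even $e>0$,
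\[
\mu_e(r+1)\ge\min\{\mu_e(r)+2,\ \mu_{e-2}(r)-2n^2\}.
\]
By induction on $e$, each $\mu_e(r)$ tends to infinity. Now take $e=2n$ and $y=\one$.
\end{proof}

\section{Cables of the boundary of a surface}\label{sec:model}

Let $\Gamma_1\subset S^3$ be the genus one surface in Figure~\ref{fig:surface}, a disk with two flat bands. Let $\Gamma_g$ be the boundary connected sum of $g$ copies of $\Gamma_1$; for $g=0$ it is a disk. The knot $\partial\Gamma_g$ is trivial. A \emph{belt} is a small unknot encircling one of the $2g$ bands.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.65,thick]
\draw (0,0)--(0,-.7)--(7,-.7)--(7,0);
\draw (1,0)--(2,0) (3,0)--(4,0) (5,0)--(6,0);
\foreach \x in {0,...,7} \draw (\x,0)--(\x,1.3);
\draw (2,1.3) arc (180:0:2.5);
\draw (3,1.3) arc (180:0:1.5);
\fill[white] (0,1.3) arc (180:0:2.5) -- (4,1.3) arc (0:180:1.5) -- cycle;
\draw (0,1.3) arc (180:0:2.5);
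\draw (1,1.3) arc (180:0:1.5);
\draw[fill=white] (-.3,.3) rectangle (1.3,1.15);
\node at (.5,.72) {$A$};
\draw[fill=white] (5.7,.3) rectangle (7.3,1.15);
\node at (6.5,.72) {$B$};
\end{tikzpicture}
\caption{With trivial tangles in the boxes, this is the surface $\Gamma_1$. Replacing its boundary by $n$ parallel strands gives the diagram $D(A,B)$.}
\label{fig:surface}
\end{figure}

\begin{definition}
A \emph{$(g,k,r)$-link} consists of $2k$ parallel copies of $\partial\Gamma_g$, taken with framing $-r$ and with $k$ copies oriented in each direction, together with any number of parallel belts on each band, oriented arbitrarily.
\end{definition}

\begin{theorem}\label{thm:model}
For each $k\ge1$ there is a constant $N_k$ such that every $(g,k,r)$-link with $r\ge gN_k$ is admissible.
\end{theorem}

It is essential for us that $N_k$ does not depend on the number of belts. The $s$ invariants of cables with balanced orientations underlie the lasagna $s$ invariants of Ren and Willis \cite{RW}, and for two strands their dependence on the framing was studied by Lewark and Zibrowius \cite{LZ}.

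Fix $n=2k$. Replace the curve in Figure~\ref{fig:surface} by $n$ blackboard parallel copies, oriented alternately. Each box then contains $2n$ alternately oriented strands. Inserting $A,B\in\cK_{2n}$ gives a bounded complex $D(A,B)$ of $\F[h]$-modules, whose homology we denote by $H(A,B)$. This is a homological functor of each variable. When $A$ and $B$ are complexes of tangles, we also write $D(A,B)$ for the resulting link, so that $H(A,B)$ is its Bar-Natan homology.

\begin{lemma}\label{lem:split}
The functor $H(-,\one)$ is nilpotent, and so is $H(\Theta^r,-)$ for every $r\ge0$.
\end{lemma}

\begin{proof}
The complex of a closed diagram does not depend on the position of the point at infinity, so we may regard $D(\Theta^r,B)$ as a diagram on $S^2$. Outside the box $B$ we see a tangle in a disk, consisting of two cabled arcs. One arc has both ends on the top of the box and follows the inner edge of the left band. The other has both ends on the bottom of the box and follows the outer edge. The twists in $\Theta^r$ do not mix the two cables, and the second cable passes over the first wherever they cross. Hence an isotopy of the tangle, fixing its endpoints, makes the two cables disjoint in the diagram.

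It follows that $H(\Theta^r,B)$ is isomorphic, naturally in $B$, to the homology of the closure of $BO$ for some $O\in\cI_0$ depending on $r$. Now apply Lemma~\ref{lem:conseq}(a) to $BO\in\cI_0$. The argument for $H(-,\one)$ is the same, with the bands interchanged.
\end{proof}

\begin{proposition}\label{prop:uniform}
There is an $r\geq0$, depending only on $k$, such that the link $D(T^{-i}\Theta^r,T^{-j})$ is admissible for all $i,j\ge0$.
\end{proposition}

\begin{proof}
Use the map $\alpha\sqcup\alpha\colon\one\to\Theta$ to form the direct limit
\[
\Phi(A,B)=\varinjlim_r H(A\Theta^r,B).
\]
Direct limits are exact, so $\Phi$ is homological in each variable. We claim that
\begin{equation}\label{eq:claim}
\Phi(A,-)\text{ is nilpotent for every }A\in\cT.
\end{equation}

For $A=\one$ this follows from Lemma~\ref{lem:split}, since each element of the limit comes from a finite stage.

Next let $C\in\cK_{2n}$ be the cone of $\alpha\colon\one_{2n}\to T_{2n}$. For any $A$ and $B$, the functor $Y\mapsto H(CAY,B)$ vanishes on $\cI_0$. The maps in the direct system preserve homological degree, so Lemma~\ref{lem:drift} gives $\Phi(CA,B)=0$. Thus $\Phi(A,B)\cong\Phi(TA,B)$, naturally in $B$, and \eqref{eq:claim} holds for all powers of $T$.

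Finally, let $A'\to A\to A''$ be an exact triangle, and suppose that $\Phi(A',-)$ and $\Phi(A'',-)$ are nilpotent. Take $z\in\Phi(A,B)$ and a cup diagram $a$ of positive width. After applying some $\alpha_a^N$ in the second variable, the image of $z$ in $\Phi(A'',T^NB)$ is zero. So $z$ now comes from $\Phi(A',T^NB)$, and a further power of $\alpha_a$ kills it. This proves \eqref{eq:claim}.

The link $D(\one,\one)$ is an $n$-component unlink, so there is an essential class $z\in H(\one,\one)$ of bidegree $(0,n)$. By Lemma~\ref{lem:ess}, its image $z_r\in H(\Theta^r,\one)$ is essential for all $r$. We lift $z$ in each box in turn. By Lemmas~\ref{lem:split} and~\ref{lem:lift}, it lifts to a class $z'\in H(E,\one)$ along some map $\pi\colon E\to\one$ with $E\in\cT\cap\cI_0$. Because $E\in\cT$, we can use \eqref{eq:claim} and apply Lemma~\ref{lem:lift} again. The image of $z'$ in $\Phi(E,\one)$ lifts to $\Phi(E,E')$, along some map $\pi'\colon E'\to\one$ with $E'\in\cI_0$. Consequently there is an $r$ for which $z_r$ is in the image of the map
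\[
H(E\Theta^r,E')\longrightarrow H(\Theta^r,\one)
\]
induced by $\pi$ and $\pi'$. Fix this $r$.

Because $E,E'\in\cI_0$, Lemma~\ref{lem:conseq}(b) shows that this map factors through $H(T^{-i}\Theta^r,T^{-j})$ for all $i,j\ge0$. Hence $z_r$ is the image of a class $w\in H(T^{-i}\Theta^r,T^{-j})$ of bidegree $(0,n)$. Choose $n$ points across the cable, outside the boxes. There is one on each component of $D(T^{-i}\Theta^r,T^{-j})$ and of $D(\Theta^r,\one)$, and the orientations and checkerboard colors of these two diagrams agree at those points. So the same operator $\epsilon$ serves in \eqref{eq:ess} for both links, and it commutes with all maps supported in the boxes. Since $\epsilon z_r$ is not torsion, neither is $\epsilon w$. Thus $w$ is essential, and $\rho\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Parallel copies of a framed knot can be permuted by an isotopy inside a tubular neighborhood, so we may assume that their orientations alternate. Let $r_0$ be the number given by Proposition~\ref{prop:uniform}, and set $N_k=2r_0$.

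Let $Q$ be the left-handed full twist on $2n$ alternately oriented strands, together with a belt around them. Its closure is $T(2n+1,-(2n+1))$, with $d=1$ for either orientation of the belt. It is therefore admissible, by Theorem~\ref{thm:ren}. Insert $i$ such tangles into the first band of $D(T^{-i}\Theta^{r_0},T^{-j})$, and $j$ into the second. The twists in the bands cancel, and we obtain the $(1,k,N_k)$-link with $i$ and $j$ belts, oriented in any prescribed way. By Lemma~\ref{lem:insert}, it is admissible.

Now let $r\ge gN_k$. Any $(g,k,r)$-link is obtained from the $n$-component unlink by inserting $g$ tangles whose closures are $(1,k,N_k)$-links, followed by $r-gN_k$ left-handed full twists. The closure of each of these twists is $T(n,-n)$ with $d=0$. So Lemma~\ref{lem:insert} applies again.
\end{proof}

\section{Linked surgeries}\label{sec:linked}

\subsection{Admissible surfaces}
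We now allow a surface to have extra boundary components, provided that they form admissible links.

\begin{definition}
Let $W$ be a closed $4$-manifold, and $K$ a knot in the boundary of $W^\circ=W\setminus\operatorname{int}B_0$. An \emph{admissible surface} for $K$ in $W$ consists of disjoint $4$-balls $B_1,\dots,B_l\subset\operatorname{int}W^\circ$, admissible links $L_i\subset\partial B_i$, and a connected cobordism
\[
F\subset W^\circ\setminus\operatorname{int}(B_1\cup\dots\cup B_l)
\]
from $L_1\cup\dots\cup L_l$ to $K$, such that $[F]=0$ in $H_2(W,B_0\cup\dots\cup B_l)\cong H_2(W)$.
\end{definition}

Here $\partial B_i$ is oriented as the boundary of $B_i$ for $i\geq1$. An ordinary nullhomologous surface is admissible, with $l=0$. The next lemma is proved in the same way as the adjunction inequality of \cite{MMSW}.

\begin{lemma}\label{lem:adj}
If $K$ has an admissible surface of genus $g$ in $\#^n\CP$, then $s(K)\ge-2g$.
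\end{lemma}

\begin{proof}
Choose a projective line in each summand, missing the balls and transverse to $F$. Its algebraic intersection with $F$ is zero. So $F$ meets the boundary of a thin neighborhood of the line in a link $T(m,-m)$ with $d=0$, which is admissible. Remove these neighborhoods, and also neighborhoods of arcs that miss $F$ and join up the inner boundary spheres. What remains of $F$ is a connected genus $g$ cobordism in $S^3\times I$, from a split union $L$ of admissible links to $K$. By \eqref{eq:cob},
\[
s(K)+1=\rho(K)\ge|L|+(1-2g-|L|)=1-2g.\qedhere
\]
\end{proof}

Take one belt on each band of $\Gamma_g$ and regard it as a dotted circle. Together with the $0$-framed knot $\partial\Gamma_g$, these circles form the standard Kirby diagram for the product of a closed genus $g$ surface with $D^2$; see \cite[Section 6.1]{GS}. In other words, we have a decomposition
\begin{equation}\label{eq:ball}
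B^4=(\Gamma_g\times D^2)\cup(2g\text{ two-handles}),
\end{equation}
in which the cocores of the two-handles are bounded by the belts. The solid torus $\partial\Gamma_g\times D^2$ is a tubular neighborhood of $\partial\Gamma_g$ in $S^3$, and its product framing is the $0$-framing.

\begin{lemma}\label{lem:balls}
Let $G_1,\dots,G_p$ be disjoint compact connected surfaces in the interior of a simply connected $4$-manifold $M$, where $G_i$ has genus $g_i$ and one boundary component. Given disjoint tubular neighborhoods $\nu G_i$, there are disjoint orientation-preserving embeddings $B^4\to\operatorname{int}M$ that restrict, under \eqref{eq:ball}, to trivializations $\Gamma_{g_i}\times D^2\to\nu G_i$.
\end{lemma}

\begin{proof}
Choose any orientation-preserving trivializations, and any $p$ disjoint orientation-preserving embeddings of $B^4$. This gives two embeddings of the disjoint union of the $1$-handlebodies $\Gamma_{g_i}\times D^2$. Their restrictions to the spines are homotopic, hence isotopic. After an ambient isotopy of the balls, the two embeddings therefore agree, except that each $1$-handle may be twisted by the generator of $\pi_1(SO(3))$. To remove such a twist, change the trivialization by a map $\Gamma_{g_i}\to SO(2)$ that has degree one on the loop through that band and degree zero on the loops through the others.
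\end{proof}

\subsection{Undoing a linked surgery}

\begin{proposition}\label{prop:undo}
Let $X$ be obtained from $W$ by a linked surgery. If $K$ has an admissible surface of genus $g$ in $X$, then it has one in $W$.
\end{proposition}

\begin{proof}
Write $S=\bigcup S_i$ and $\gamma=\bigcup\gamma_i$. Let $Z$ be the result of surgery on $\gamma$ alone, which replaces each $\nu\gamma_i=S^1\times B^3$ by $D^2\times S^2$. Then $X$ is obtained from $Z$ by replacing each $\nu S_i$ with $B^3\times S^1$. Let $F$ be an admissible surface in $X$, with balls $B_0,\dots,B_l$. We may assume that the balls lie in $W\setminus(\nu S\cup\nu\gamma)$.

\smallskip
\emph{Step 1: Cutting $F$ open.} By general position $F$ misses the circles $\{0\}\times S^1$, so it lies in $Z\setminus S$. The kernel of $H_2(Z\setminus S)\to H_2(X)$ is generated by push-offs of the $S_i$. Tubing $F$ to suitable push-offs, we arrange that $[F]=0$ in $H_2(Z)$, keeping the genus of $F$ and keeping it disjoint from $S$.

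After a further isotopy, $F$ meets the $i$th copy of $D^2\times S^2$ in $D^2\times P_i$, for a finite nonempty set $P_i$. Since $F\cdot(\{0\}\times S^2)=0$, the set $P_i$ has the same number $k_i$ of points of each sign. Removing these disks from $F$ leaves a connected surface $F_0\subset W$ of genus $g$. Identify $B^3$ with $[-1,1]\times D^2$ so that $P_i$ lies in the interior of $\{-1\}\times D^2$. Then
\[
\nu\gamma_i=S^1\times[-1,1]\times D^2,\qquad F_0\cap\nu\gamma_i=S^1\times P_i .
\]

\emph{Step 2: Surfaces for the circles.} The complement in $W$ of $\nu\gamma$ and the balls is simply connected. So the curve $S^1\times\{1\}\times\{0\}\subset\partial\nu\gamma_i$ bounds an immersed surface $G_i'$ there. The linking hypothesis gives $G_i'\cdot S_j=\delta_{ij}$. We also have $G_i'\cdot F_0=0$, because $G_i'$ can be capped off in $Z$ by a disk disjoint from $F$, and $[F]=0$. For each pair $i<j$, add parallel copies of $S_j$ to $G_i'$ to make $G_i'\cdot G_j'=0$. This affects none of the other intersection numbers just listed.

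Resolve the double points of each $G_i'$ and tube its components together. Whenever $G_i'$ meets one of the connected surfaces $F_0$, $S_j$ or $G_j'$ (with $j\ne i$ in the last case) in two points of opposite sign, remove them by adding a tube to $G_i'$ along an arc in that surface. In the end the $G_i'$ are embedded, and disjoint from each other and from $F_0$. Moreover $G_i'$ meets $S$ in a single transverse point, which lies on $S_i$. Let
\[
G_i=G_i'\cup(S^1\times[-1,1]\times\{0\}),
\]
and let $g_i$ be its genus.

\smallskip
\emph{Step 3: Changing the framing.} The product structure on $\nu\gamma_i$ frames the normal bundle of $G_i$ along $\partial G_i$. Under an orientation-preserving trivialization $\Gamma_{g_i}\times D^2\cong\nu G_i$, this becomes a framing $-r_i$ of the knot $\partial\Gamma_{g_i}\subset S^3$. Up to a fixed sign, $r_i$ is the relative normal Euler number of $G_i$. In particular it does not depend on the trivialization.

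For $t\in\Z$, take $|t|$ parallel copies of $S_i$, oriented according to the sign of $t$, and resolve their intersections with $G_i$. Each copy is a sphere meeting $G_i$ once, so the genus of $G_i$ does not change. Since $S_i\cdot S_i=0$, the Euler number changes by $2t$. The new surface is still disjoint from $F_0$ and from the other $G_j$. As $g_i$ and $k_i$ are independent of $t$, we can arrange that
\[
r_i\ge g_iN_{k_i}\quad\text{for all }i.
\]

\emph{Step 4: New balls.} Let $\nu G_i$ be the union of $\nu\gamma_i$ with a thin neighborhood of $G_i'$. It meets $F_0$ exactly in $S^1\times P_i$, which consists of $2k_i$ parallel copies of $\partial G_i$ with framing $-r_i$. Apply Lemma~\ref{lem:balls} in the complement of $B_0,\dots,B_l$. We get disjoint balls $B_i'$, each obtained from $\nu G_i$ by adding two-handles as in \eqref{eq:ball}. Make the cores of these handles transverse to $F_0$, and make the handles thin. Then $F_0$ meets them in parallel copies of their cocores. Hence $F_0\cap\partial B_i'$ is a $(g_i,k_i,r_i)$-link, and it is admissible by Theorem~\ref{thm:model}.

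Let $F'$ be $F_0$ with those cocores removed. It is connected and has genus $g$. Since $[F]=0$ in $H_2(Z)$, excision shows that $[F_0]=0$ in $H_2(W,\nu\gamma\cup\bigcup B_j)$. As $\nu\gamma\subset\bigcup B_i'$, it follows that $[F']=0$ in $H_2(W,\bigcup B_i'\cup\bigcup B_j)$. Thus $F'$ is an admissible surface for $K$ in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linked}]
Apply Proposition~\ref{prop:undo} once for each linked surgery, starting from the last, and then apply Lemma~\ref{lem:adj}.
\end{proof}

\section{Zero surgeries and homotopy $4$-spheres}\label{sec:apps}

\subsection{Zero surgery homeomorphisms}
Let $L$ and $L'$ be $p$-component links, and let $\phi\colon S^3_0(L)\to S^3_0(L')$ be an orientation-preserving homeomorphism. Suppose that $L$ bounds disjoint nullhomologous disks in $W_+^\circ$, and that $\overline L$ bounds disjoint nullhomologous disks in $W_-^\circ$, where $W_\pm$ are closed and simply connected. Let $V_\pm$ be the exteriors of these disks, so that $\partial V_\pm=\pm S^3_0(L)$. Following \cite{MP}, write $X(L')$ for the $0$-trace of $L'$ and set
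\[
X_+=V_+\cup_\phi-X(L'),\qquad X_-=V_-\cup_\phi X(L').
\]
The next lemma rests on the description of a doubled $2$-handle as surgery on a circle, which is used in a similar way for ribbon homology cobordisms in \cite{DLVW}.

\begin{lemma}\label{lem:double}
The manifold $X_+\#X_-$ is obtained from $W_+\#W_-$ by a linked surgery.
\end{lemma}

\begin{proof}
Let $Y=S^3_0(L)$. The linking numbers of $L$ vanish, so its meridians $\mu_1,\dots,\mu_p$ form a basis of $H_1(Y)\cong\Z^p$. Let $\gamma\subset Y$ be the preimage under $\phi$ of the $0$-framed meridians of $L'$. Attaching $2$-handles to $Y\times I$ along $\gamma$ gives a cobordism $C$ from $Y$ to $S^3$, namely the punctured trace turned upside down. Thus $X_\pm^\circ=V_\pm\cup\pm C$. The components of $\gamma$ also form a basis of $H_1(Y)$. After handle slides, reordering and changes of orientation, we may assume that $[\gamma_i]=[\mu_i]$. Isotope $\gamma$ into $S^3\setminus\nu L$.

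In $W_+\#W_-=W_+^\circ\cup_{S^3}W_-^\circ$, the two families of disks join up to form disjoint nullhomologous spheres $S_1,\dots,S_p$. With suitable orientations we have $\lk(\gamma_i,S_j)=\delta_{ij}$. Surgery on these spheres gives $V_+\cup_YV_-$. Now do surgery on $\gamma$, using its framing in $Y$ together with the normal direction to $Y$. Each $D^2\times S^2$ that we glue in splits along the equator of $S^2$ into a $2$-handle and its mirror image. So this surgery replaces a collar of $Y$ by $C\cup_{S^3}-C$, and the result is $X_+^\circ\cup_{S^3}X_-^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replacing $K'$ by its mirror if necessary, we may assume that the homeomorphism preserves orientation. Since $K$ is BPH-slice, both $K$ and $\overline K$ are H-slice in $\#^n\CP$ for some $n$. Apply Lemma~\ref{lem:double} with $W_\pm=\#^n\CP$. By \cite[Lemma 3.3]{MP} and its proof, $X_\pm$ are simply connected, $K'$ is H-slice in $X_+$, and $\overline{K'}$ is H-slice in $X_-$; in each case the disk is the core of the $2$-handle of the trace. Hence both knots are H-slice in $X_+\#X_-$. Theorem~\ref{thm:linked} gives $s(K')\ge0$ and $-s(K')=s(\overline{K'})\ge0$.
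\end{proof}

\begin{remark}
Iterating the construction of \cite{MP} does not help. Consider the knots $K$ such that $K$ and $\overline K$ are both H-slice in some simply connected manifold as in Theorem~\ref{thm:linked}. A connected sum of two such manifolds is again one. So this class of knots is closed under mirroring, concordance and connected sum and, by the proof above, under passing to a knot with the same $0$-surgery. The invariant $s$ vanishes on all of it.
\end{remark}

\subsection{Homotopy $4$-spheres}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
It suffices to show that $X$ or $X\#-X$ is obtained from $S^4$ by a linked surgery. The same is then true with the orientation reversed, so Theorem~\ref{thm:linked} applies to both $K$ and $\overline K$.

In case (b), we may assume that the $5$-manifold has a single $0$-handle. It then has $p$ $1$-handles and $p$ $2$-handles, for some $p$. The boundary of the $1$-handlebody is $\#^p(S^1\times S^3)$, which is the result of surgery on a trivial link of $p$ spheres in $S^4$. We get $X$ from it by surgery on the attaching circles of the $2$-handles. These circles form a basis for the first homology, so after handle slides they are homologous to the meridians of the spheres. Thus $X$ is obtained by a linked surgery.

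In case (a), we may assume that there are no $3$-handles, by turning the decomposition upside down if necessary. Then $X^\circ$ is built from handles of index at most $2$, and $X\#-X=\partial(X^\circ\times I)$ is as in (b).

In case (c), apply Lemma~\ref{lem:double} with $W_\pm=S^4$, using the given slice disks and their mirror images. Then $X_+\#X_-=X\#-X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ribbon}]
Let $V$ be the given $4$-manifold. We have $H_1(V,\partial V)\cong H^3(V)=0$, so the meridian of $K$ generates $H_1(V)$. Attaching a $0$-framed $2$-handle along the meridian gives a homology ball with boundary $S^3$ and with no $3$-handles, in which $K$ bounds the cocore. Theorem~\ref{thm:spheres}(a) gives $s(K)=0$.

If the closed monodromy of a fibered knot extends over a handlebody, take $V$ to be the mapping torus of the extension, as in \cite{CG}. It is built from handles of index at most $2$, and has $H_1(V)=\Z$ and $\chi(V)=0$. So it has the homology of a circle.
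\end{proof}

\subsection{Questions}\label{sec:questions}
Step 3 in the proof of Proposition~\ref{prop:undo} needs embedded spheres of square zero. We do not know how to supply them in the following two situations, which remain open.

\begin{question}
If $K$ is H-slice in $\#^n\CP$ and $S^3_0(K)\cong S^3_0(K')$ by an orientation-preserving homeomorphism, must $s(K')\ge0$?
\end{question}

By Theorem~\ref{thm:main}, in a counterexample $K$ could not be H-slice in any $\#^n\bCP$.

\begin{question}[cf.\ \cite{FGMW}]
Does Theorem~\ref{thm:spheres} hold for every homotopy $4$-sphere?
\end{question}

A counterexample would need both $1$-handles and $3$-handles in every handle decomposition.

\end{document}
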